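\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
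\title{On $K_1$ of Euclidean polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zakharevich's conjecture that the scissors congruence group $K_1(E^n)$ vanishes, in dimensions $n\le 4$. It follows that the group of scissors automorphisms of a polytope of dimension $2$, $3$ or $4$ is simple. We also show that the conjecture in any one dimension $n\ge 8$ implies the Beilinson--Soul\'e vanishing conjecture for the weight two part of $K_4(\R)$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K_m(E^n)$ be the $K$-groups of the assembler of $n$-dimensional Euclidean polytopes and isometries. The group $K_0(E^n)$ is the subject of Hilbert's third problem, which Sydler and Jessen settled in dimensions three and four. The group $K_1(E^n)$ measures the congruences themselves. Zakharevich \cite{Zak} showed that its elements are represented by two ways of assembling one polytope from the same pieces. She also computed $K_1$ for segments under translation, where it is detected by the Sah--Arnoux--Fathi invariant of interval exchanges.

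Zakharevich conjectured that no such invariant exists for piecewise isometries in higher dimensions, that is, that $K_1(E^n)=0$ for all $n\ge2$. The conjecture is recorded by Kupers, Lemann, Malkiewich, Miller and Sroka in the introduction of \cite{KLMMS}, where all of these groups are listed as unknown. Our main result proves it in the dimensions treated by Sydler and Jessen.

\begin{maintheorem}\label{thm:A}
$K_1(E^n)=0$ for $n=2,3,4$.
\end{maintheorem}

The planar case is a short calculation, and the substance of the theorem is in dimensions three and four. We give two applications of the theorem and its methods. The first concerns the group $\Aut(P)$ of scissors congruences from a polytope $P$ to itself.

\begin{maintheorem}\label{thm:B}
If $P$ is a nonempty Euclidean polytope of dimension $2$, $3$ or $4$, then $\Aut(P)$ is a simple group.
\end{maintheorem}

We do not decide the conjecture for any $n\ge5$. The second application shows that the full conjecture contains an open problem about motivic cohomology. Write $K_4^{(2)}(F)=H^0(F,\Q(2))$ for the weight two part of $K_4(F)\otimes\Q$. The Beilinson--Soul\'e conjecture predicts that it is zero.

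\begin{maintheorem}\label{thm:C}
For every $n\ge8$ there is a surjection $K_1(E^n)\to\R\otimes_\Q K_4^{(2)}(\R)$.
\end{maintheorem}

We start from Malkiewich's description of $K_m(E^n)$ as group homology \cite{Mal}. The closest earlier work is that of Dupont and Sah \cite{DS90}. They used $O(4)$ and the quaternions to prove that $H_2(SO(3);\R^3)=0$, which is the homological content of Sydler's theorem. Theorem~\ref{thm:A} needs the next degree: we prove that $H_3(SO(3);\R^3)$ is generated by the homology of a maximal torus.

To do so we embed $O(4)\times O(4)$ in the split group $O(4,4)$. A class which did not come from the torus would give a nonzero functional on a certain representation of $O(4,4)$. We show that this representation is very small when restricted to two different abelian unipotent subgroups, and a Heisenberg group then forces the root groups to act unipotently. This makes the functional invariant under $GL_4(\R)$, after which a polarity shows that it equals its own negative. The Heisenberg step is an algebraic relative of the Stone--von Neumann theorem. The last step is analogous to the use of duality in \cite{KRS}.

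Section~\ref{sec:hom} reduces Theorem~\ref{thm:A} to three statements about orthogonal groups. Section~\ref{sec:quat} proves the first of them and reduces the second to the vanishing of one homomorphism, which is shown in Section~\ref{sec:main}. Sections~\ref{sec:aut} and~\ref{sec:bs} contain the applications. The proof of the unipotence statement is deferred to Section~\ref{sec:unip}, and the third statement is proved in Appendix~\ref{app:top}.

\section{$K_1$ as group homology}\label{sec:hom}

All groups are discrete and all homology is rational. Tensor and exterior powers are over $\Q$ unless marked otherwise. For a functor $\Phi$ from a poset to vector spaces, $\hocolim\Phi$ is the complex with $\bigoplus_{x_0<\dots<x_k}\Phi(x_0)$ in degree $k$. A superscript $t$ twists an $O(n)$-module by the determinant. We often use that a group has no homology with coefficients in a module on which a central element acts by $-1$.

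By \cite[Theorem 1.6]{Mal}, $K_m(E^n)$ is a rational vector space and
\[K_m(E^n)\cong H_m\big(\R^n\rtimes O(n);\mathrm{Pt}(E^n)^t\big).\]
Here $\mathrm{Pt}(E^n)$ is the reduced homology of the poset of proper nonempty affine subspaces, which is concentrated in degree $n-1$. The homotopy orbits of this poset under translations are $\hocolim_{E\subsetneq\R^n}BE$, where $E$ runs over linear subspaces, and $H_q(BE)=\Lambda^qE$. Put
\[C^q(n)=\mathrm{cone}\Big(\hocolim_{E\subsetneq\R^n}\Lambda^qE\to\Lambda^q\R^n\Big).\]
The complex $C^0(n)$ is acyclic, and dilation by $2$ acts on $C^q(n)$ by $2^q$. So, as in \cite{Dup82},
\begin{equation}\label{eq:weights}
K_1(E^n)\cong\bigoplus_{q\ge1}H_{n+1-q}\big(O(n);C^q(n)^t\big).
\end{equation}

\begin{definition}
Let $M^q_a=C_*(O(a);(\Lambda^q\R^a)^t)$ and $A_b=C_*(O(b);\Q^t)$. Block sum gives maps $M^q_a\otimes A_b\to M^q_{a+b}$.
\end{definition}

The complex $M^q_a$ is acyclic unless $a\equiv q \pmod 2$, and $A_b$ is acyclic unless $b$ is even. The homology of $A_2$ lies in odd degrees.

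\begin{proposition}\label{prop:reduce}
Theorem~\ref{thm:A} follows from these three statements.
\begin{itemize}
\item[(a)] $H_1(M^2_2)=0$.
\item[(b)] $M^q_{n-2}\otimes A_2\to M^q_n$ is surjective on $H_3$ for $(n,q)=(3,1)$ and $(4,2)$.
\item[(c)] $M^n_{n-2}\otimes A_2\to M^n_n$ is surjective on $H_1$ for $n=3,4$.
\end{itemize}
\end{proposition}

\begin{proof}
A flag in $\R^n$ is the same as an ordered orthogonal decomposition. By Shapiro's lemma, the $q$-th summand of \eqref{eq:weights} is computed by the total complex of a cube with entries $M^q_{n_0}\otimes A_{n_1}\otimes\dots\otimes A_{n_k}$, where the $n_i$ are positive with sum $n$. Only $q\equiv n\pmod2$ contributes. For $n=2$ the total complex is equivalent to $M^q_2$, and (a) applies. For $n=3,4$ it is equivalent to the cone of $M^q_{n-2}\otimes A_2\to M_n^q$. We need this map to be surjective in degree $n+1-q$ and injective in degree $n-q$, where $n-q\in\{0,2\}$. Surjectivity is (b) and (c). The source has no homology in degrees $0$ and $2$, by (a) and the finiteness of $O(1)$.
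\end{proof}

\section{A comparison of $O(4)$ and $SU(2)$}\label{sec:quat}

Let $G$ be the group of unit quaternions in $\HH$, let $T=G\cap\C$, and let $N=T\cup jT$. The group $G$ acts on $\HH=\R\oplus\g$ by conjugation. Since $\g_T=\R i$ and $j$ inverts both $T$ and $i$,
\begin{equation}\label{eq:N}
H_k(N;\Q)=0\ \text{ for $k$ odd},\qquad H_k(N;\g)=0\ \text{ for $k$ even}.
\end{equation}
Sah's stability theorem \cite{Sah86} says that $H_k(O(m))\to H_k(O(m+1))$ is onto for $k\le m$. The case $k=m=2$, due to Mather, gives
\begin{equation}\label{eq:mather}
H_2(G,N;\Q)=0.
\end{equation}

\begin{lemma}\label{lem:conn}
Let $M$ be a module over the ring $\HH\otimes\HH$, with $g\in G$ acting by $g\otimes g$. Then $H_k(G,N;M)=0$ for $k\le1$. The same holds for $M=\g$ and for trivial modules.
\end{lemma}

\begin{proof}
Identify $G/N$ with the set of lines in $\g$, and let $I\subset\Q[G/N]$ be the augmentation kernel. Then $H_k(G,N;M)=H_{k-1}(G;I\otimes M)$. Any two lines have a common perpendicular, so $I$ is generated by the plane $I_0$ of elements supported on the three coordinate axes. The binary tetrahedral group $G_0$ acts on $I_0$ through $G_0/Q_8$, without invariants.

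The group $G_0$ consists of rational quaternions. The averages of $g\otimes g$ over $Q_8$ and over $G_0$ are equal, because both act on $\C^2\otimes_\C\C^2$ as the projection to $\Lambda^2_\C\C^2$. So $G_0$ acts trivially on $M^{Q_8}$, and $(I_0\otimes M)_{G_0}=0$. Hence $(I\otimes M)_G=0$. For the last sentence, take $M=\HH$ with $(a\otimes b)x=ax\bar b$.
\end{proof}

The group $G\times G$ acts on $\HH$ by $x\mapsto gxh^{-1}$, as the double cover of $SO(4)$.

\begin{lemma}\label{lem:torus}
Statement \textup{(a)} holds. The $G$-module $H_k(1\times N;\Lambda^2\HH)$ is a sum of copies of $\g$ if $k$ is even, and is a trivial module if $k$ is odd. For $k=0$ it is identified with $\g$ by $x\wedge y\mapsto\mathrm{Im}(x\bar y)$.
\end{lemma}

\begin{proof}
The ring map $\Q[T]\to\C$ is onto. Let $\mathfrak m$ be its kernel. Conjugating the second factor of $\C\otimes\C$ gives
\[H_k(T;\C\otimes\C)=\mathrm{Tor}_k^{\Q[T]}(\C,\C)=\Lambda^k_\C(\mathfrak m/\mathfrak m^2),\]
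since $\Q[T]$ is a filtered union of smooth algebras. The reflection in $O(2)$ acts on this as an antilinear involution, so the group is $\C\otimes_\R D_k$, where $D_k$ is the fixed part. The exchange of the factors of $\C\otimes\C$ acts as the reflection followed by the exchange of the arguments of $\mathrm{Tor}$. The latter is an algebra map which is $-1$ on $\mathfrak m/\mathfrak m^2$, so it is $(-1)^k$. Thus for $k=1$ no nonzero class is odd under both the reflection and the exchange of factors. This is (a).

In the same way $H_k(1\times T;\HH\otimes\HH)=(\HH\otimes_\C\HH)\otimes_\R D_k$, and $j$ acts by $x\otimes y\otimes d\mapsto xj^{-1}\otimes jy\otimes d$. The coinvariants of $j$ are $\HH\otimes_\R D_k$. On these $G$ acts by conjugation, and the exchange of factors acts by $x\otimes d\mapsto(-1)^k\bar x\otimes d$. Now take its $(-1)$-eigenspace.
\end{proof}

\begin{definition}
Let $Z=H_3(G,N;\g)$. Let $\zeta_1,\zeta_2:H_3(G\times G;\Lambda^2\HH)\to Z$ be induced by the two projections to $G$, with coefficient maps $x\wedge y\mapsto\mathrm{Im}(x\bar y)$ and $x\wedge y\mapsto\mathrm{Im}(\bar xy)$. Quaternion conjugation exchanges them, so $\zeta_1+\zeta_2$ defines a map
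\[\zeta:H_3(O(4);\Lambda^2\HH)\to Z.\]
\end{definition}

The map $\zeta$ factors through $H_3(O(4);\Lambda^2_\R\HH)$, and on that group it vanishes on the image of the homology of $O(2)\times O(2)$.

\begin{proposition}\label{prop:zeta}
If $\zeta=0$ then $Z=0$ and statement \textup{(b)} holds.
\end{proposition}

\begin{proof}
Let $\Theta=H_3(G\times N,N\times N;\Lambda^2\HH)$. In the spectral sequence
\[E^2_{ik}=H_i\big(G,N;H_k(1\times N;\Lambda^2\HH)\big)\]
the columns $i\le1$ and the entry $(2,1)$ vanish, by Lemmas~\ref{lem:conn} and~\ref{lem:torus} and \eqref{eq:mather}. So the first projection gives $\Theta\cong Z$. By Lemma~\ref{lem:torus} and \eqref{eq:N}, $H_2(N\times N;\Lambda^2\HH)=0$. Every element of $\Theta$ therefore lifts to $H_3(G\times N;\Lambda^2\HH)$, where $\zeta_2$ vanishes. So $\zeta$ is onto, and the hypothesis gives $Z=\Theta=0$. The vanishing of $Z$ is (b) for $n=3$.

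The groups $H_k(1\times G,1\times N;\HH\otimes\HH)$ are left $\HH\otimes\HH$-modules. Using Lemma~\ref{lem:conn} twice, the product of pairs $(G,N)\times(G,N)$ has no homology with coefficients in $\HH\otimes\HH$ below degree $4$. With the vanishing of $\Theta$ and of its mirror image, this gives $H_3(G\times G,N\times N;\Lambda^2\HH)=0$. So $H_3(M^2_4)$ is generated by $H_3(O(2)\times O(2);(\Lambda^2\R^4)^t)$. The summand $\R^2\otimes\R^2$ of the coefficients contributes nothing, and the other two summands are conjugate in $O(4)$. This is (b) for $n=4$.
\end{proof}

\section{$K_1$ in dimensions three and four}\label{sec:main}

In this section we show that $\zeta=0$. Write $W$ for the Euclidean space $\HH$. Give $V=W\oplus W$ the quadratic form $|x|^2-|y|^2$, and let $\pi_\pm:V\to W$ be the projections. Put $\Gamma=O(W)\times O(W)\subset O(V)$. A subspace is \textsl{isotropic} if the form vanishes on it, and \textsl{Lagrangian} if it is maximal isotropic. The isotropic subspaces of $V$ are the graphs of isometries between subspaces of $W$.

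The first lemma is a case of the connectivity of opposition complexes in buildings (see \cite{Abr96}). We include the short proof.

\begin{lemma}\label{lem:affine}
Let $V'$ have a form $Q$ of signature $(m,m)$, and let $\cA(V')$ be the poset of cosets of isotropic subspaces. Then $\widetilde H_k(\cA(V'))=0$ for $k<m$. The cone of
\[\hocolim_{E\ \mathrm{isotropic}}\Lambda^qE\to\Lambda^qV'\]
has no homology in degrees at most $m-q$.
\end{lemma}

\begin{proof}
The link of a point is the building of $V'$, which is $(m-2)$-connected by the Solomon--Tits theorem. So a class of degree less than $m$ is supported on finitely many cosets $A$ of positive dimension. For a generic $c\in V'$, the function $Q(x-c)$ is affine and nonconstant on each of them. Let $A_c\subset A$ be its zero set. The inclusions $A\supset A_c\subset\mathrm{aff}(A_c,c)\supset\{c\}$ contract the support inside $\cA(V')$. For the second claim, take homotopy orbits under translations, and then the part on which dilation by $2$ acts by $2^q$.
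\end{proof}

We need a functorial resolution of a vector space $E$. The bar complex of the group $E$ is split by the Eulerian idempotents, and its first summand has homology $E$ in degree one and no other homology \cite[Section 4.5]{Lod98}. Shifting that summand gives a resolution $\sR(E)\to E$, in which $\sR_i(E)$ is the image of an idempotent of $\Q[S_{i+1}]$ on $\Q[E^{i+1}]$. For a real subspace $E\subset V$, let $\sR[E]\subset\sR(V)$ be the graded subspace coming from tuples whose real span is $E$. Then $\sR(V)=\bigoplus_E\sR[E]$, and $\sR_i[E]=0$ for $i<\dim E-1$.

\begin{definition}
Let $\cP$ be a set of pairs $(E,F)$ of subspaces of $V$, closed under making $E$ and $F$ smaller. It defines a subcomplex
\[C(\cP)=\bigoplus_{(E,F)\in\cP}\sR[E]\otimes\sR[F]\ \subset\ \sR(V)\otimes\sR(V).\]
We write $S$, $Y$ and $Y'$ for the complexes given by these conditions:
\[S:\ E+F\text{ isotropic};\qquad Y:\ E\text{ isotropic},\ E\perp F;\qquad Y':\ F\text{ isotropic},\ E\perp F.\]
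\end{definition}

A union of such subcomplexes indexed by a poset is equivalent to their homotopy colimit, provided that each summand lies in a smallest one. So there are natural equivalences
\[C(\cP)\simeq\hocolim_{\cP}E\otimes F,\qquad S\simeq\hocolim_{D\ \mathrm{isotropic}}D\otimes D.\]
Applying the augmentation in the second factor also gives $Y\simeq\bigoplus_{E\ \mathrm{isotropic}}\sR[E]\otimes E^\perp$.

\begin{lemma}\label{lem:kernels}
A $\Gamma$-invariant linear map on $H_2(S)$ vanishes on the kernels of $H_2(S)\to H_2(Y)$ and $H_2(S)\to H_2(Y')$.
\end{lemma}

\begin{proof}
By symmetry it is enough to show that $H_3(Y/S)_\Gamma=0$. Filter $Y/S$ by the degree of the first factor. Then $E^1_{ik}=\bigoplus_E\sR_i[E]\otimes H_k(Q_E)$, where
\[Q_E=\mathrm{cone}\Big(\hocolim_{D\supset E\ \mathrm{isotropic}}D/E\to E^\perp/E\Big).\]
A nonzero term has $i\ge\dim E-1$, and $k\ge4-\dim E$ by Lemma~\ref{lem:affine}. So $i+k\ge3$, and $H_3(Y/S)$ has a finite filtration by quotients of $E^1$-terms. Consider the element of $\Gamma$ which is $1$ on $\pi_+E\oplus\pi_-E$ and $-1$ on the orthogonal complement. It fixes $E$ pointwise and is $-1$ on $E^\perp/E$, so it acts on the summand indexed by $E$ as $-1$. Hence the $E^1$-terms have no coinvariants.
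\end{proof}

For any group $\Delta$ and any nonnegatively graded complex $X$ of $\Delta$-modules with $H_1(X)=0$, there is a natural exact sequence
\[H_3(\Delta;X)\to H_3(\Delta;H_0(X))\xrightarrow{\ \partial\ }H_2(X)_\Delta.\]
By Lemma~\ref{lem:affine} this applies to $S^-=\hocolim_{D\ \mathrm{isotropic}}\Lambda^2D$, and $H_0(S^-)=\Lambda^2V$. The two projections of $\Gamma$, with coefficient maps $\Lambda^2\pi_\pm$, define
\[\psi=\zeta\circ(\pi_+)_*-\zeta\circ(\pi_-)_*:H_3(\Gamma;\Lambda^2V)\to Z.\]

\begin{lemma}\label{lem:phi}
There is a linear map $\varphi:H_2(S^-)_\Gamma\to Z$ with $\psi=\varphi\partial$.
\end{lemma}

\begin{proof}
We must show that $\psi$ vanishes on the image of $H_3(\Gamma;S^-)$. Since $\psi$ factors through the coefficients $\Lambda^2_\R V$, we may replace $S^-$ by $\bar S=\hocolim_D\Lambda^2_\R D$. Only subspaces of dimension at least $2$ occur in $\bar S$. Let $\bar S_L$ be the subcomplex of flags in the diagonal $L\subset W\oplus W$, with its action of the diagonal subgroup $O(W)$. On $H_3(O(W);\bar S_L)$ the two terms of $\psi$ agree.

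Both groups act transitively on their flags of each type. If the largest member of a flag has dimension $4-m$, then its two stabilizers differ only in one factor, which is $O(m)\times O(m)$ in $\Gamma$ and $O(m)$ in $O(W)$. This changes rational homology only for a flag consisting of one plane $D$. The relative homology for that flag is
\[H_*(O(2);\Lambda^2_\R D)\otimes H_*(O(2)\times O(2),O(2)).\]
It begins in degree $3$ and is a quotient of the absolute homology. So $H_3(\Gamma;\bar S)$ is generated by $H_3(O(W);\bar S_L)$ and $H_3(O(2)^3;\Lambda^2_\R D)$. On the latter both terms of $\psi$ vanish, since they factor through $O(2)\times O(2)$.
\end{proof}

We also write $\varphi$ for its composite with $H_2(S)\to H_2(S^-)_\Gamma$.

\begin{definition}
Let $\cM$ be the $O(V)$-module
\[\cM=H_2(S)\big/\{x\mid \varphi(gx)=0\text{ for all }g\in O(V)\}.\]
\end{definition}

Identify $\Lambda^2_\R V$ with the Lie algebra of $O(V)$ by $(a\wedge b)x=\langle a,x\rangle b-\langle b,x\rangle a$. We use the same symbol for a subalgebra of nilpotent elements and for its group. Thus a Lagrangian $L$ gives the abelian group $U_L=L\wedge L$, which acts trivially on $L$ and on $V/L$.

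\begin{proposition}\label{prop:unip}
If $\Pi\subset V$ is an isotropic plane, then every element of $\Pi\wedge\Pi$ acts locally unipotently on $\cM$.
\end{proposition}

The proof is in Section~\ref{sec:unip}.

Let $L=\{(x,x)\}$ and $L^*=\{(y,-y)\}$, and identify both with $W$ by $\pi_+$. The group $GL(W)$ embeds in $O(V)$, acting by $g$ on $L$ and by its inverse transpose on $L^*$. This extends the diagonal embedding of $O(W)$. Let $X\subset S$ be the complex of pairs $E\subset L$, $F\subset L^*$ with $E\perp F$. In the model $X\simeq\hocolim E\otimes F$, exchanging the two factors defines an involution $\tau$. It commutes with $O(W)$ and normalizes $GL(W)$.

\begin{lemma}\label{lem:GL}
The restriction of $\varphi$ to $H_2(X)$ is $GL(W)$-invariant.
\end{lemma}

\begin{proof}
The map $X\to Y$ factors, up to equivalence, through $Y_L=\bigoplus_{E\subset L}\sR[E]\otimes E^\perp$. The subcomplex $\sR(L)\otimes L$ has homology only in degree zero, and $U_L$ acts trivially on the quotient. So $U_L$ acts trivially on $H_2(Y_L)$. By Lemma~\ref{lem:kernels}, the image of $H_2(X)$ in $\cM$ lies in $\cM^{U_L}$.

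Choose any basis $e_i$ of $L$, with dual basis $f_i$ of $L^*$. The groups $\R\,e_1\wedge e_2$ and $\R\,f_1\wedge f_2$ are the upper and lower unipotent subgroups $x(t)$ and $y(t)$ of a copy of $SL_2(\R)$. Its diagonal subgroup is $h(t)=\mathrm{diag}(t,t,1,1)\in GL(W)$. With $w$ the usual Weyl element, $y(t)=x(1/t)\,w\,h(t)\,x(1/t)$. So for $s\in\cM^{U_L}$,
\begin{equation}\label{eq:sl2}
y(t)s=x(1/t)\,w\,h(t)s.
\end{equation}
By Proposition~\ref{prop:unip}, $x(t)v$ and $y(t)v$ are polynomials in $t\in\Q$ for each $v\in\cM$. Hence $h(t)s$ is a Laurent polynomial, and $\cM^{U_L}$ is the sum of subspaces on which $h(t)$ acts by $t^k$ for $t\in\Q^\times$. For a nonzero $s$ of weight $k$, the left side of \eqref{eq:sl2} is a polynomial with constant term $s$, and the right side has degree at most $k$. So $k\ge0$, and $y(t)s=s$ if $k=0$.

The same holds for $h'(t)=\mathrm{diag}(1,1,t,t)$. The rational scalars $h(t)h'(t)$ act trivially on $\hocolim E\otimes F$. So any $s$ in the image of $H_2(X)$ has weight zero for both $h$ and $h'$, and is fixed by $y(1)$. The basis was arbitrary, so $s$ is fixed by $U_{L^*}$. The groups $U_L$ and $U_{L^*}$ generate the identity component of $O(V)$, which contains $GL^+(W)$. Finally $\varphi$ is $O(W)$-invariant.
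\end{proof}

\begin{lemma}\label{lem:polarity}
$H_0(X)$ is the kernel $\mathfrak s$ of the inner product $W\otimes W\to\R$, and $H_1(X)=0$. The involution $\tau$ acts trivially on $H_2(X)_{GL(W)}$.
\end{lemma}

\begin{proof}
Let $\widetilde W=\R e\oplus W\oplus\R p$, and let $\eta$ be the coefficient of $e$. Let $\cD$ be the poset of subspaces of $\widetilde W$ which neither contain $p$ nor lie in $\ker\eta$. It is equivalent to the simplicial set of tuples in $\eta^{-1}(1)$ whose span does not contain $p$. A generic point $c$ can be adjoined to any finitely many such tuples whose spans have dimension at most $4$. So $\widetilde H_k(\cD)=0$ for $k\le3$. Also, a $4$-cycle $\sum n_\sigma\sigma$ is the sum of the boundaries of the $n_\sigma(c,\sigma)$. So $H_4(\cD)$ is generated by \textsl{apartments}: boundaries of bases $v_0,\dots,v_5\in\eta^{-1}(1)$ such that $p=\sum\lambda_iv_i$ with all $\lambda_i\ne0$.

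Let $\cU$ be the unipotent radical of the stabilizer of the flag $\R p\subset\ker\eta$. It is a central extension of $W\times W^*$ by $\R$, with commutator given by evaluation. Replace $\cD$ by its poset of intervals, which has the same realization. Each interval is $\cU$-conjugate to exactly one interval $[\R e+E,\ \R e+F^\perp]$ with $E\subset W$, $F\subset W^*$ and $E\perp F$. The stabilizer of this interval is $E\times F$. So $\cD_{h\cU}\simeq\hocolim B(E\times F)$.

Rescale $W$ and $W^*$ independently by rational numbers, and take the part of weight $(1,1)$. For $H_{k+2}(\cD_{h\cU})$ this is $H_k(X)$. For $H_*(\cU)$ it is $\mathfrak s$, in degree $2$, by the spectral sequence of the central extension. The connectivity of $\cD$ now gives the first claim. It also shows that $H_2(X)$ is spanned by the weight $(1,1)$ components of apartments.

Let $s$ be such a component. Define a symmetric form $b$ on $\widetilde W$ for which the $v_i$ are orthogonal and $b(v_i,v_i)=1/\lambda_i$. Then $b(p,\cdot)=\eta$, so $b$ induces a nondegenerate form on $W=\ker\eta/\R p$, and thus inverse isomorphisms $\flat:W\to W^*$ and $\sharp$. Orthogonal complement for $b$ is an order-reversing involution of $\cD$. It is equivariant for the automorphism $u\mapsto(u^*)^{-1}$ of $\cU$, which induces $(v,\xi)\mapsto(-\xi^\sharp,-v^\flat)$ on $W\times W^*$. On the second homology of the stabilizers this sends $v\wedge\xi$ to $v^\flat\wedge\xi^\sharp=-\xi^\sharp\wedge v^\flat$. So it acts on $H_2(X)$ as $-g\tau$ for some $g\in GL(W)$. On the apartment it is the antipodal map of $S^4$, which has degree $-1$. Hence $g\tau s=s$.
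\end{proof}

\begin{theorem}\label{thm:zeta}
$\zeta=0$. In particular $H_3(SO(2);\R^3)\to H_3(SO(3);\R^3)$ is surjective.
\end{theorem}

\begin{proof}
Let $x\in H_3(O(W);\Lambda^2W)$. Let $x'\in H_3(O(W);\mathfrak s)$ be its image under $a\wedge b\mapsto a\otimes b-b\otimes a$. Then $\tau x'=-x'$, so $\partial x'\in H_2(X)_{O(W)}$ maps to zero in $H_2(X)_{GL(W)}$ by Lemma~\ref{lem:polarity}. By Lemma~\ref{lem:GL}, $\varphi\partial x'=0$.

By naturality of $\partial$ along $X\to S^-$, this says that $\psi$ vanishes on the image of $x'$ in $H_3(\Gamma;\Lambda^2V)$. On $L\otimes L^*$ the map $\Lambda^2\pi_\pm$ is $a\otimes b\mapsto\pm a\wedge b$. So that value of $\psi$ is $\zeta(2x)-\zeta(-2x)=4\zeta(x)$. The last sentence follows from Proposition~\ref{prop:zeta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We apply Proposition~\ref{prop:reduce}. Statement (a) is in Lemma~\ref{lem:torus}, (b) follows from Theorem~\ref{thm:zeta} and Proposition~\ref{prop:zeta}, and (c) is Proposition~\ref{prop:top}.
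\end{proof}

\section{Application: Scissors automorphism groups}\label{sec:aut}

By \cite{KLMMS}, $\Aut(P)^{\mathrm{ab}}\cong K_1(E^n)$ for every nonempty $n$-dimensional polytope $P$. So Theorem~\ref{thm:A} says that these groups are perfect for $n=2,3,4$. Simplicity then follows from the commutator argument of Higman and Epstein. We use two classical facts (see \cite{Sah79,KLMMS}). A polytope is scissors congruent to a part of any polytope of larger volume. By Zylev's cancellation theorem, a scissors congruence between two parts of a polytope extends to a scissors automorphism.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $f\neq1$ lie in a normal subgroup of $\Aut(P)$. Choose a nonempty polytope $U\subset P$ such that $U$ and $f(U)$ have disjoint interiors. For $a,b\in\Aut(U)$ we have $[[a,f],b]=[a,b]$. Since $\Aut(U)$ is perfect, the normal subgroup contains it. By the two facts above, the subgroup contains every element whose support has volume less than $\epsilon=\mathrm{vol}(U)$.

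Now let $g\in\Aut(P)$, and cut $P$ into pieces $P_1,\dots,P_k$ of volume less than $\epsilon/2$. The restriction of $g$ to $P_1$ extends to an automorphism $g_1$ of $P_1\cup g(P_1)$, and $g_1^{-1}g$ is supported in $P_2\cup\dots\cup P_k$. By induction $g$ is a product of elements with support of volume less than $\epsilon$.
\end{proof}

\section{Application: The Beilinson--Soul\'e conjecture}\label{sec:bs}

Theorem~\ref{thm:C} is the combination of the two propositions of this section. By \eqref{eq:N}, $H_4(G,N)$ is the cokernel of $H_4(T)\to H_4(G)$.

\begin{proposition}
For $n\ge8$ there is a surjection $K_1(E^n)\to\R\otimes H_4(G,N)$.
\end{proposition}

\begin{proof}
Let $q=n-4$, and define $\bar C^q(n)$ and $\bar M_a$ as $C^q(n)$ and $M^q_a$ were defined, but with $\Lambda^q_\R$ in place of $\Lambda^q$. We use the computation of translational scissors congruence groups by Dupont and Morelli (\cite[Chapters 3 and 4]{Dup01}, \cite{Mor93}). It says that the homology of $\bar C^q(n)$ is concentrated in degree $n-q$, and that $C^q(n)\to\bar C^q(n)$ is an isomorphism on homology in degrees at most $n-q$. So by \eqref{eq:weights}, $K_1(E^n)$ surjects onto $H_5(O(n);\bar C^q(n)^t)$.

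Let $Q$ be the cone of $A_2\otimes A_2\to A_4$, and let $Q'$ be the cone of $\bar M_{n-2}\otimes A_2\to\bar M_n$. The cube in the proof of Proposition~\ref{prop:reduce} reduces to a square, which gives an exact sequence
\[H_5(O(n);\bar C^q(n)^t)\to H_4(\bar M_{n-4}\otimes Q)\to H_4(Q').\]
The middle group has $\R\otimes H_4(Q)$ as a summand, since $H_0(\bar M_{n-4})=\R$. As $H_3(A_2\otimes A_2)=0$, the group $H_4(Q)$ is the quotient of $H_4(A_4)=H_4(G)\oplus\Lambda^2H_2(G)$ by the classes from the maximal torus. By \eqref{eq:mather} this quotient is $H_4(G,N)$. It remains to show that $\R\otimes H_4(A_4)$ maps to zero in $H_4(Q')$.

The Hodge star identifies $\bar M_a$ with $C_*(O(a);\Lambda^{a-q}_\R\R^a)$, and block sums with wedge products. By stabilizing, it is enough to treat $n=8$. Call a class in $H_4(O(8);\Lambda^4_\R\R^8)$ \textsl{decomposable} if it comes from $\bar M_6\otimes A_2$. By Lemma~\ref{lem:conn} and \eqref{eq:mather}, the groups $H_1(O(4);\Lambda^2_\R W)$ and $H_2(O(4);\Lambda^4_\R W)$ come from the maximal torus. So any block product with a class from one of them is decomposable.

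Let $x\in H_4(SO(4))$ and $\omega\in\Lambda^4_\R W$. Embed $SO(4)$ diagonally in the orthogonal group of the Euclidean space $W\oplus W$. The image of $\omega$ under $w\mapsto(aw,bw)$ is an invariant vector $\sum a^{4-i}b^i\omega_i$. The classes $x\otimes\omega_i$ thus define a quartic form in $(a,b)$ with values in $H_4(O(8);\Lambda^4_\R\R^8)$. This form is invariant under rotations, since these are induced by elements of $O(8)$ which centralize the diagonal. Hence $2\,x\otimes\omega_0=x\otimes\omega_2$.

The right side is a sum of products of two classes from $H_*(SO(4);\Lambda^2_\R W)$. This homology vanishes in degree $0$, and in degree $2$ because $H_2(G;\g)=0$ \cite{DS90}. So one factor has degree $1$, and $x\otimes\omega_2$ is decomposable.

For the left side, write the diagonal of $x$ as $x\otimes1+\sum x'\otimes x''+1\otimes x$, with $x'$ and $x''$ of degree $2$. The coefficient $\omega_0$ belongs to the first block. So the middle terms give decomposable classes, and the last term gives zero because $H_0(O(4);\Lambda^4_\R W)=0$. The first term is therefore decomposable, as required.
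\end{proof}

\begin{proposition}
There is a surjection $H_4(G,N)\to K_4^{(2)}(\R)$.
\end{proposition}

\begin{proof}
A complex representation $\rho$ of a group $\Delta$ gives a map $\ch_2(\rho):H_4(\Delta)\to K_4^{(2)}(\C)$. Up to a nonzero constant, it is the projection of $H_4(GL(\C))$ to its indecomposables $K_4(\C)\otimes\Q$ and then to weight two. It satisfies the usual formulas for the Chern character \cite{Gil81}.

We first show that $\ch_2$ is onto for the standard representation of $SL_2(\C)$. Consider the rank filtration of the spectrum $K(\C)$ \cite{Rog92,KRS}. Its $r$-th quotient has no rational homology in degrees at most $2r-2$, for $r\ge2$ \cite{GKRW}. So only $r=1,2$ contribute to $K_4(\C)\otimes\Q$, and $r=1$ contributes $\Lambda^4\C^\times$, in weight four. The second quotient has the homology of $GL_2(\C)$ relative to the monomial matrices. Rationally this is the homology of $\C^\times\times(SL_2(\C),N_\C)$, where $N_\C$ is the normalizer of the diagonal torus. Duality is inversion on the first factor and is inner on the second. So the invariant part in degree $4$ is $H_4(SL_2(\C),N_\C)$, which is a quotient of $H_4(SL_2(\C))$ since $H_3(N_\C)=0$. Duality acts trivially in weight two, and the claim follows.

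Let $I\subset K_4^{(2)}(\R)$ be the image of $\ch_2$ for the isometry group $O^1(1,5)$ of hyperbolic space. By \cite{BBD98}, $O(m)\to O^1(1,m)$ is an isomorphism on $H_k$ for $k<m$. With Sah's stability theorem, this shows that $I$ is also the image for $G\times G\to O(4)$. That representation is $\rho_1\otimes\rho_2$, where $\rho_i$ is the standard representation of the $i$-th factor, and $\ch_2(\rho_1\otimes\rho_2)=2\ch_2(\rho_1)+2\ch_2(\rho_2)$. So $I=\ch_2(H_4(G))$. The image of $H_4(T)$ is zero, since it has weight four.

The representation $SL_2(\C)\to O^1(1,3)$ is $\rho\otimes\bar\rho$. So $I$ contains $y+\bar y$ for every $y\in K_4^{(2)}(\C)$. Therefore $I=K_4^{(2)}(\R)$.
\end{proof}

\section{Unipotent subgroups of $O(4,4)$}\label{sec:unip}

This section proves Proposition~\ref{prop:unip}.

\begin{definition}
Let $U$ be an abelian group and $\cF$ a family of subgroups. A $U$-module is \textsl{$\cF$-torsion} if it is the union of a continuous well-ordered chain of submodules, starting at zero, such that each successive quotient is fixed by some member of $\cF$.
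\end{definition}

This class is closed under submodules, quotients, extensions and colimits. It contains any module generated by vectors which are each killed by a power of the augmentation ideal of a member of $\cF$. We also use the following property.
\begin{itemize}
\item[(T)] In an $\cF$-torsion module, a nonzero subspace which is stable under a subgroup $U'\subset U$ contains a nonzero vector fixed by $U'\cap U''$ for some $U''\in\cF$.
\end{itemize}
To see this, take the first term of the chain which meets the subspace.

For an isotropic vector $c\ne0$, let $U_c$ be the abelian group $c\wedge c^\perp$.

\begin{lemma}\label{lem:torsion}\
\begin{enumerate}
\item As a $U_c$-module, $\cM$ is torsion for the family of subgroups $c\wedge L$, where $L$ is a Lagrangian containing $c$.
\item For any Lagrangian $L$, the $U_L$-module $\cM$ is torsion for the family of real lines in $U_L$.
\end{enumerate}
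\end{lemma}

\begin{proof}
In each case we find invariant subcomplexes $S_1,S_2\subset S$ such that
\begin{itemize}
\item[(i)] $H_2(S/(S_1+S_2))=0$,
\item[(ii)] $H_1(S_1\cap S_2)$ is torsion, and
\item[(iii)] the images of $H_2(S_1)\to H_2(Y)$ and $H_2(S_2)\to H_2(Y')$ are torsion.
\end{itemize}
This is enough. By (iii) and Lemma~\ref{lem:kernels}, the images of $H_2(S_1)$ and $H_2(S_2)$ in $\cM$ are torsion. By (i) and the Mayer--Vietoris sequence, the quotient of $\cM$ by these images is a subquotient of $H_1(S_1\cap S_2)$.

(1) Define $S_1$ by the condition $E\subset c^\perp$, and $S_2$ by $F\subset c^\perp$. Then
\[S/(S_1+S_2)\simeq\hocolim_D\big(D/(D\cap c^\perp)\big)^{\otimes2}.\]
This is the chain complex of the poset of isotropic $D\not\subset c^\perp$, with constant coefficients $(V/c^\perp)^{\otimes 2}$. Let $V'$ be the orthogonal complement of a hyperbolic plane containing $c$. Projecting $\{x\in D\mid\langle x,c\rangle=1\}$ to $V'$ identifies this poset with $\cA(V')$. Since $V'$ has signature $(3,3)$, (i) follows from Lemma~\ref{lem:affine}.

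An isotropic subspace of $c^\perp$ lies in a Lagrangian $L$ containing $c$, and is then fixed pointwise by $c\wedge L$. So every chain module of $S_1\cap S_2$ is torsion, which gives (ii). The map $S_1\to Y$ factors through $\bigoplus\sR[E]\otimes E^\perp$, summed over isotropic $E\subset c^\perp$. On each summand some $c\wedge L$ acts unipotently, so this complex is torsion too. With the symmetric argument for $S_2$, this gives (iii).

(2) Write $\bar E$ for the image of $E$ in $V/L$. Define $S_1$ by $\dim\bar E\le2$, and $S_2$ by $\dim\bar F\le1$. In degrees at most $2$ we have $\dim E+\dim F\le4$, so $S=S_1+S_2$ in those degrees. This gives (i).

If $\dim\bar E\le2$, then $L\cap E^\perp$ contains independent vectors $a,b$. The line $\R\,a\wedge b$ fixes $E$ pointwise and acts unipotently on $\sR[E]\otimes E^\perp$. So (iii) follows as before.

For subspaces $B,B'\subset V/L$, define $S_{B,B'}\subset S$ by $\bar E\subset B$ and $\bar F\subset B'$. These complexes are $U_L$-invariant, and $S_1\cap S_2$ is their homotopy colimit over $\dim B\le2$ and $\dim B'\le1$. So for (ii) it suffices to show that each of them has torsion homology. Choose $0\ne a\in L$ orthogonal to $B+B'$. For every pair occurring in $S_{B,B'}$, the subspace $E+F+\R a$ is isotropic. Hence
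\[S_{B,B'}\simeq\hocolim_{D\ni a\ \mathrm{isotropic}}D_B\otimes D_{B'},\qquad D_B=\{x\in D\mid\bar x\in B\}.\]
The group $a\wedge L$ changes each vector of such a $D$ by a multiple of $a$. So it preserves $D$, $D_B$ and $D_{B'}$, and it acts unipotently on this complex. This gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unip}]
Write $\Pi^\perp=\Pi\oplus V''$, where $V''$ has signature $(2,2)$. The group $\cH=\Pi\wedge\Pi^\perp$ is a Heisenberg group with center $C=\Pi\wedge\Pi$ and quotient $\Pi\otimes_\R V''$. The commutator of $a\otimes x$ and $b\otimes y$ is $\pm\langle x,y\rangle\,a\wedge b$. The centralizer $J$ of $C$ in $O(V)$ contains $\cH$, the groups $U_c$ for $c\in\Pi$, and the groups $U_L$ for $L\supset\Pi$.

Suppose that $z\in C$ is not locally unipotent on $\cM$. Then $\cM[(z-1)^{-1}]$ is a nonzero module over $\Q[J][(z-1)^{-1}]$. Let $\cM'$ be a simple subquotient. It inherits the torsion properties of Lemma~\ref{lem:torsion} for the subgroups just listed. By Schur's lemma, $\cM'$ is a representation of $J$ over some field $k$, on which $C$ acts by a character $\chi:C\to k^\times$ with $\chi(z)\ne1$.

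Let $\mathfrak b\subset\Pi\otimes_\R V''$ be a real subspace whose preimage $\cH(\mathfrak b)$ in $\cH$ is abelian. Let $\cM'(\mathfrak b)$ be the span of the eigenvectors of $\cH(\mathfrak b)$ in $\cM'$. It is an $\cH$-submodule, and it has the following property.
\begin{itemize}
\item[(E)] An element $u\in\cH$ which does not centralize $\cH(\mathfrak b)$ has no eigenvector in any $\cH$-subquotient of $\cM'(\mathfrak b)$.
\end{itemize}
Indeed, the subquotient is a direct sum of eigenspaces of $\cH(\mathfrak b)$, and $u$ permutes these by multiplying their characters by $\chi([u,\cdot])^{\pm1}$. This character has infinite order, because $[u^n,\cdot]:\cH(\mathfrak b)\to C$ is onto for every $n\ne0$.

Let $c,c'$ be a basis of $\Pi$. By Lemma~\ref{lem:torsion}(1), some nonzero vector of $\cM'$ is fixed by $c\wedge L_0$ for a Lagrangian $L_0\ni c$. Since $\chi\neq1$, we have $c'\notin L_0$. So $(c\wedge L_0)\cap\cH$ maps onto $c\otimes E_0$, where $E_0$ is the image of $L_0\cap\Pi^\perp$ in $V''$. This is a Lagrangian plane in $V''$, and $\cM'(c\otimes E_0)\ne0$.

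Now apply (T) to this subspace and the subgroup $U_{c'}\cap\cH$ of $U_{c'}$. In the same way, we find in $\cM'(c\otimes E_0)$ an eigenvector of $\cH(c'\otimes E_0')$, for some Lagrangian plane $E_0'$. By (E), $E_0'\perp E_0$, so $E_0'=E_0$. The two groups commute, and so they have a common eigenvector. Thus $\cM'(\Pi\otimes E_0)\ne0$.

Choose a Lagrangian plane $E_\infty\subset V''$ transverse to $E_0$, and let $L=\Pi\oplus E_\infty$. Then
\[U_L=\cH(\Pi\otimes E_\infty)\times(E_\infty\wedge E_\infty).\]
The second factor is a line. It moves $E_0$ through Lagrangian planes $E_t$, $t\in\R$, which are transverse to each other and to $E_\infty$. Consider the nonzero $U_L$-module
\[\cM''=\sum_{t\in\R}\cM'(\Pi\otimes E_t).\]
The sum is direct, since by (E) two different terms have no common nonzero $\cH$-subquotient.

An element of $U_L$ outside $\cH$ translates the index $t$, so it fixes no nonzero vector of $\cM''$. An element of $\cH(\Pi\otimes E_\infty)$ outside $C$ fixes none, by (E). The element $z\in C$ fixes none either. So no real line in $U_L$ fixes a nonzero vector of $\cM''$. This contradicts Lemma~\ref{lem:torsion}(2) and (T).
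\end{proof}

\appendix

\section{The summand of top weight}\label{app:top}

Here we prove statement (c) of Proposition~\ref{prop:reduce}. Let $n\ge3$, and consider the sequence
\begin{equation}\label{eq:top}
0\to\Sigma\to\bigoplus_H\Lambda^nH\to\Lambda^n\R^n\xrightarrow{\det}\R\to0,
\end{equation}
where $H$ runs over the hyperplanes of $\R^n$ and $\Sigma$ is defined as the kernel. Call an element of $\Sigma$ \textsl{axial} if the hyperplanes on which it is supported contain a common line.

\begin{lemma}\label{lem:axial}
The sequence \eqref{eq:top} is exact, and $\Sigma$ is spanned by axial elements.
\end{lemma}

\begin{proof}
Let $I$ be the quotient of $\bigoplus\Lambda^nH$ by the axial elements. We define $d(f)\in I$ for each $n$-tuple $f=(v_1,\dots,v_n)$. If $f$ is linearly dependent, $d(f)$ is its wedge in $\Lambda^nH$ for a hyperplane $H$ containing it. The choice of $H$ does not matter, because two hyperplanes share a line.

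A \textsl{shear} replaces a column $v_i$ by $v_i+sv_j$. This changes the wedge by that of the dependent tuple with $sv_j$ in place of $v_i$, which we call the \textsl{witness} of the shear. If $f$ is a basis of determinant $t$, choose a sequence of shears from $(te_1,e_2,\dots,e_n)$ to $f$, and let $d(f)$ be the sum of the witnesses. The existence of this sequence shows that \eqref{eq:top} is exact.

A closed sequence of shears which leaves one column unchanged has witnesses forming an axial element. In Steinberg's presentation of $SL_n(\R)$ by elementary matrices \cite[\S6]{Ste68}, the relations are additivity, the commutator relations, and multiplicativity of the elements $h_{ij}(t)$. Each of these changes at most two columns. So $d(f)$ is well defined.

Suppose that the wedges of tuples $f_a$ satisfy a relation $\sum n_a[f_a]=0$, and that all $f_a$ have the same nonzero vector $w$ in some column $j\ge2$. We claim that $\sum n_ad(f_a)=0$. Choose a basis $u$ of determinant one with $u_j=w$, and put $u(t)=(tu_1,u_2,\dots,u_n)$ and $t_a=\det f_a$. Each $f_a$ with $t_a\ne0$ is reached from $u(t_a)$ by shears which leave column $j$ unchanged. Since $\sum n_at_a=0$, we have $\sum n_a[u(t_a)]=0$. So the witnesses and the dependent $f_a$ together form an axial element, and
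\[\sum n_ad(f_a)=\alpha(u),\qquad\text{where }\alpha(u)=\sum n_ad(u(t_a)).\]
The same argument shows that $\alpha(u)=\alpha(u')$ whenever $u$ and $u'$ are bases of determinant one which agree in column $2$ or in column $3$. Such moves connect $u$ to the standard basis, where $\alpha$ vanishes. This proves the claim.

It follows that $d$ is additive in each column. It vanishes on tuples with two equal columns. So it defines a left inverse of $I\to\Lambda^n\R^n$.
\end{proof}

\begin{proposition}\label{prop:top}
Statement \textup{(c)} holds.
\end{proposition}

\begin{proof}
Twist \eqref{eq:top} by the determinant. The reflection $r_H$ then acts by $-1$ on the summand indexed by $H$, so $O(n)$ has no homology with coefficients in the direct sum. The last term becomes a trivial module, and $H_1(O(n);\R)=0$. Hence $H_1(M^n_n)$ is generated by the cycles $\sum_H[r_H]\otimes y_H$ with $(y_H)\in\Sigma$. For an axial element, all the $r_H$ fix a common line. By Lemma~\ref{lem:axial}, $H_1(M^n_n)$ is therefore generated by
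\[H_1\big(O(1)\times O(n-1);(\Lambda^n\R^n)^t\big)=\bigoplus_{i\ \mathrm{odd}}\Lambda^i\R\otimes H_1(M^{n-i}_{n-1}).\]
For $n=3$ the term $i=1$ vanishes by (a), and the term $i=3$ is $H_1(M^3_1\otimes A_2)$. For $n=4$ the term $i=1$ comes from $M^4_2\otimes A_2$ by the case $n=3$. So does the term $i=3$, because $H_1(G,N;\g)=0$ by Lemma~\ref{lem:conn}.
\end{proof}

\end{document}
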